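\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Stabilisation and soliton resolution for semilinear damped waves
in $\RR^d$ under the geometric control condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the semilinear damped Klein--Gordon equation in $\RR^d$, $d\leq3$.
The damping satisfies the geometric control condition and may vanish on most of
the space. The nonlinearity is subcritical, and is not assumed to be analytic or
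compactly supported. We show that a bounded entire solution which dissipates no
energy is an equilibrium. It follows that every bounded solution splits
asymptotically into equilibria, and that defocusing equations are exponentially
stabilised.

\vspace{3mm}

On consid\`ere l'\'equation de Klein--Gordon semi-lin\'eaire amortie dans
$\RR^d$, $d\leq3$, sous la condition de contr\^ole g\'eom\'etrique. La
non-lin\'earit\'e, sous-critique, n'est suppos\'ee ni analytique ni \`a support
compact. On montre qu'une solution enti\`ere born\'ee qui ne dissipe pas
d'\'energie est un \'equilibre. On en d\'eduit la d\'ecomposition des solutions
born\'ees en \'equilibres et la stabilisation exponentielle dans le cas
d\'efocalisant.
\end{abstract}

\section{Introduction}

Burq and Joly proved in \cite{BJ} that the geometric control condition makes
linear damped waves in $\RR^d$ decay exponentially. We show that the same
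condition governs the large solutions of the nonlinear equation. For a
defocusing nonlinearity independent of $x$, we obtain the following statement.

\begin{theorem}\label{th-simple}
Let $d\leq3$ and let $\gamma\geq0$ be bounded and uniformly continuous on
$\RR^d$. Assume that, for some $L,\alpha>0$,
$$\int_0^L\gamma(x+s\xi)\,ds\geq\alpha\qquad\text{for all }
(x,\xi)\in\RR^d\times\mathbb S^{d-1}.$$
Let $f\in\Cc^1(\RR)$ satisfy $sf(s)\geq0$ and
$|f'(s)|\leq C(|s|^\sigma+|s|^{p-1})$, where $0<\sigma\leq p-1$, and $p<5$ if
$d=3$. Then there exists $\lambda>0$ with the following property. For each
$E_0$ there is $M$ such that every solution of
$$\partial_t^2u+\gamma(x)\partial_tu=\Delta u-u-f(u)$$
with initial energy $E(0)\leq E_0$ satisfies $E(t)\leq Me^{-\lambda t}E(0)$ for
all $t\geq0$.
\end{theorem}

\subsection{The semilinear equation:}

All functions are real valued. For $d\in\{1,2,3\}$, we study
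\begin{equation}\label{eq}
\partial_t^2u+\gamma(x)\partial_tu=\Delta u-u-f(x,u),\qquad
U=(u,\partial_tu)\in X=H^1(\RR^d)\times L^2(\RR^d).
\end{equation}
The following two hypotheses are in force throughout.
\begin{itemize}
\item[(GCC)] We have $\gamma\in L^\infty(\RR^d)$ and $\gamma\geq\gamma_0\geq0$,
where $\gamma_0$ is uniformly continuous and, for some $L,\alpha>0$,
$\int_0^L\gamma_0(x+s\xi)\,ds\geq\alpha$ for all
$(x,\xi)\in\RR^d\times\mathbb S^{d-1}$.
\item[(F)] The functions $f$ and $\partial_sf$ are continuous on
$\RR^d\times\RR$, and $f(x,s)=f_\infty(s)$ for $|x|\geq R_0$. For some
$\sigma>0$ and $p\geq 1$, with $p<5$ if $d=3$,
$$|\partial_sf(x,s)|\leq C(1+|s|^{p-1}),\qquad f_\infty(0)=0,\qquad
|f_\infty'(s)|\leq C|s|^\sigma\ \text{ for }|s|\leq1.$$
\end{itemize}
There is no sign condition in (F). We may assume $\sigma\leq1$, $p\geq3$ and
$R_0\geq1$. Solutions are taken in the Strichartz class recalled in the
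Appendix. With $F(x,s)=\int_0^sf(x,s')\,ds'$, the energy satisfies
\begin{equation}\label{energy}
E(t)=\frac12\|U(t)\|_X^2+\int F(x,u(t))\,dx,\qquad
E'(t)=-\int\gamma|\partial_tu|^2\,dx.
\end{equation}
We denote by $\Ec$ the set of solutions $Q\in H^1(\RR^d)$ of
$-\Delta Q+Q+f(x,Q)=0$. We denote by $\Ec_\infty$ the set of \emph{non-zero}
solutions $Q\in H^1(\RR^d)$ of $-\Delta Q+Q+f_\infty(Q)=0$.

\subsection{Geometric control and unique continuation:}

To pass from linear decay to the dynamics of large solutions, one must identify
the solutions with constant energy. For such a solution, $w=\partial_tu$
vanishes where $\gamma>0$ and solves a wave equation with the time-dependent
potential $\partial_sf(x,u)$. The geometric control condition gives no direct
reason for $w$ to vanish everywhere. Indeed, even for smooth potentials, local
uniqueness can fail across a time-like surface which is not pseudo-convex
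\cite{AB}.

\vspace{3mm}

{\noindent\bf Some previous works:}\\
This difficulty has been handled in two ways. The first is to assume that
$\gamma$ is bounded below outside a ball, so that zero can be propagated inwards
through spheres. This is the setting of Zuazua \cite{Zuazua}, of Dehman, Lebeau
and Zuazua \cite{DLZ}, and of Aloui, Ibrahim and Nakanishi \cite{AIN}.

The second is to assume that $f$ is analytic in $s$. It was introduced by Joly
and Laurent \cite{JL}, who also deduced a result for generic $f$, and was
developed by Laurent and Loyola \cite{LL}. In unbounded domains, \cite{JL} still
requires a lower bound on $\gamma$ near infinity. Under (GCC) alone, Burq and
Joly \cite[Section 6.3]{BJ} obtain stabilisation and a global attractor when $f$
is compactly supported in $x$ and, if $d\geq2$, smooth and analytic in $s$. This
excludes every non-zero $f$ independent of $x$.

For focusing equations with constant damping, the splitting of solutions into
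equilibria goes back to Feireisl \cite{Feireisl}. See also Li and Zhao
\cite{LZ}, Burq, Raugel and Schlag \cite{BRS} for radial data, and C\^ote,
Martel and Yuan \cite{CMY} in dimension one. With constant damping,
\eqref{energy} controls $\partial_tu$ on the whole space, and no unique
continuation is needed.

\vspace{3mm}

{\noindent\bf Main results:}\\
Our main result is that, in Euclidean space, (GCC) is enough for unique
continuation.

\begin{theorem}\label{th-main}
Assume {\rm(GCC)} and {\rm(F)}. Let $u$ be a solution of \eqref{eq} on
$\RR\times\RR^d$ such that
$$\sup_{t\in\RR}\|U(t)\|_X<\infty\qquad\text{and}\qquad\gamma\,\partial_tu=0.$$
Then $\partial_tu=0$.
\end{theorem}

The trajectory is not assumed to be compact, even up to translations. The
theorem therefore applies to arbitrary weak limits of solutions, and this leads
to the following form of soliton resolution.

\begin{theorem}\label{th-res}
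Assume {\rm(GCC)} and {\rm(F)}. Let $u$ be a solution of \eqref{eq} with
$\sup_{t\geq0}\|U(t)\|_X<\infty$. Then $\|\partial_tu(t)\|_{L^2}\to0$ as
$t\to+\infty$. Moreover, every sequence $t_n\to+\infty$ has a subsequence along
which
$$\Big\|u(t_n)-Q_0-\sum_{j=1}^JQ_j(\cdot-y_n^j)\Big\|_{H^1}\longrightarrow0.$$
Here $J\geq0$, $Q_0\in\Ec$, $Q_1,\dots,Q_J\in\Ec_\infty$, and the points $y_n^j$
satisfy $|y_n^j|\to\infty$ and $|y_n^j-y_n^k|\to\infty$ for $j\neq k$.
\end{theorem}

{\noindent\bf Some extensions and applications:}
\begin{itemize}
\item[i)] Section \ref{sect-applis} gives exponential stabilisation, which
contains Theorem \ref{th-simple}, a compact global attractor, and exact
controllability between large states.
\item[ii)] A term $ms$ with $m>-1$ may be added to $f$, since rescaling $(t,x)$
restores the mass $1$ and preserves (GCC). Thus any subcritical
$f\in\Cc^2(\RR)$ with $f(0)=0$ and $f'(0)>-1$ is covered.
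\item[iii)] The proof contains a linear uniqueness theorem for bounded
time-dependent potentials, valid in every dimension (Theorem \ref{th-uc}).
\end{itemize}

{\noindent\bf Remarks:}
\begin{itemize}
\item[i)] A typical example is a damping supported on a periodic array of
disjoint balls which leaves no long free segment. The undamped region is then
connected and unbounded. Locally, zero would have to be propagated outwards
through spheres, which is the wrong direction for pseudo-convexity. We propagate
it from infinity instead.
\item[ii)] We first prove decay faster than any exponential, and then exclude it
by a Carleman estimate. This scheme is borrowed from proofs of the absence of
embedded eigenvalues, such as \cite{FH}. Unique continuation from null infinity
for waves was proved by Alexakis, Schlue and Shao \cite{ASS,AS}. Our weight is
different: it grows linearly and its zero set is a time-like cone.
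\item[iii)] The proof uses no scattering theory and no Morawetz estimate. Such
tools are available for special defocusing nonlinearities, but under (F) the
undamped equation may have moving solitons.
\item[iv)] Unlike \cite{BJ}, we treat only the flat metric, and the nonlinear
results are restricted to $d\leq3$. Theorem \ref{th-res} does not assert that
the profiles are independent of the sequence $(t_n)$. We also keep the uniformly
continuous minorant $\gamma_0$: whether it can be dispensed with, a question
raised in \cite{BJ}, is not settled here.
\end{itemize}

\section{Proof of Theorem \ref{th-main}}\label{sect-proof}

We reduce the theorem to two statements, which are proved in Sections
\ref{sect-cone} and \ref{sect-uc}. We write $P=\partial_t^2-\Delta+1$ and
$z=(t,x)$. The notation $B(z,D)$ refers to a ball of $\RR^{1+d}$, and $B(x,D)$
to a ball of $\RR^d$. Let $u$ be as in Theorem \ref{th-main}, so that
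$Pu+f(x,u)=0$. Constants may depend on $u$, but not on time or position.

\vspace{3mm}

\noindent{\it $\bullet$ First step: gain of one derivative.}\\
As in \cite{DLZ,JL}, regularity comes from observability and subcriticality. Put
$w_h=u(\cdot+h)-u$, where the shift is in time. Then $\gamma\partial_tw_h=0$. On
any interval $I$ of length $T$, Proposition \ref{prop-obs} and Lemma
\ref{lem-nl}\,i) give
$$\|w_h\|_{S(I)}\leq C\|Pw_h\|_{L^1(I,L^2)}
\leq\tfrac12\|w_h\|_{S(I)}+C\|w_h\|_{L^\infty(I,L^2)}.$$
The last term is at most $C|h|$. Hence $U$ is Lipschitz from $\RR$ to $X$.

For almost every $t$ we have $u(t)\in L^{2p}$, so the equation
$-\Delta u+u=-\partial_t^2u-f(x,u)$ yields $u(t)\in H^2$ and
$\|u(t)\|_{H^2}\leq C(1+\|u(t)\|_{L^{2p}}^p)$. If $d\leq2$, the right-hand side
is bounded. If $d=3$, Agmon's inequality
$\|u\|_{L^\infty}^2\leq C\|u\|_{H^1}\|u\|_{H^2}$ gives
$$\|u\|_{L^{2p}}^p\leq\|u\|_{L^6}^3\|u\|_{L^\infty}^{p-3}
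\leq C\|u\|_{H^2}^{(p-3)/2},$$
and $(p-3)/2<1$. In both cases, using weak continuity in time,
\begin{equation}\label{H2}
\sup_{t\in\RR}\big(\|u(t)\|_{H^2}+\|\partial_tu(t)\|_{H^1}\big)<\infty.
\end{equation}
Since $d\leq3$, interpolation on a unit ball then gives
\begin{equation}\label{Linf}
\|u(t)\|_{L^\infty(B(x,1))}\leq C\|u(t)\|_{L^2(B(x,1))}^{1/4}.
\end{equation}
In particular, $V=\partial_sf(x,u)$ is bounded. The function $w=\partial_tu$
satisfies
\begin{equation}\label{eq-w}
Pw+Vw=0,\qquad\gamma_0w=0,
\end{equation}
and $(w,\partial_tw)$ is bounded with values in $X$. It is also continuous,
because $Vw\in L^\infty(\RR,L^2)$.

\vspace{3mm}

\noindent{\it $\bullet$ Second step: the solution travels slower than light.}\\
Finite speed of propagation makes $u$ small outside a light cone. We need the
following stronger fact.

\begin{prop}\label{prop-cone}
There exist $c_0\in(0,1)$ and $\kappa,C>0$ such that
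$|u(t,x)|\leq Ce^{-\kappa|x|}$ whenever $|x|\geq c_0|t|$.
\end{prop}

\noindent{\it $\bullet$ Third step: linear unique continuation.}

\begin{theorem}\label{th-uc}
Let $d\geq1$ and let $\gamma_0$ be as in {\rm(GCC)}. Let
$V\in L^\infty(\RR^{1+d})$ satisfy, for some $c_0\in(0,1)$,
$$|V(t,x)|\leq C(1+|x|)^{-1/2}\qquad\text{when }|x|\geq c_0|t|.$$
If $w$ solves \eqref{eq-w} and $(w,\partial_tw)$ is bounded and continuous from
$\RR$ to $X$, then $w=0$.
\end{theorem}

By Proposition \ref{prop-cone} and (F), the potential $\partial_sf(x,u)$ decays
exponentially in the region $|x|\geq c_0|t|$. Theorem \ref{th-uc} therefore
gives $\partial_tu=0$, which proves Theorem \ref{th-main}.

\section{Proof of Theorem \ref{th-main}: decay outside a time-like cone}
\label{sect-cone}

We begin with two linear lemmas, valid in any dimension. Put
$Z_R=(-R,R)\times B(0,R)$ and $\ell=2L+4$. In the next lemma, it is essential
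that $\ell$ does not depend on $\eps$.

\begin{lemma}\label{lem-loc}
For each $\eps>0$ there is $C_\eps$ such that, for all $z\in\RR^{1+d}$ and all
$w\in H^1(z+Z_\ell)$ with $Pw\in L^2(z+Z_\ell)$ and $\gamma_0w=0$,
$$\|w\|_{H^1(z+Z_1)}\leq\eps\|w\|_{H^1(z+Z_\ell)}
+C_\eps\|Pw\|_{L^2(z+Z_\ell)}.$$
\end{lemma}
\begin{proof}
Otherwise, after translation, there are points $x_n$ and functions $w_n$ with
$$\|w_n\|_{H^1(Z_\ell)}=1,\quad\|w_n\|_{H^1(Z_1)}\geq\eps,\quad
\|Pw_n\|_{L^2(Z_\ell)}\to0,\quad\gamma_0(x_n+\cdot)w_n=0.$$
Along a subsequence, $w_n\rightharpoonup w$ in $H^1(Z_\ell)$ and
$\gamma_0(x_n+\cdot)\to\gamma_\infty$ locally uniformly. The function
$\gamma_\infty$ satisfies (GCC) with the same constants. So the open set
$\omega=\{\gamma_\infty>0\}$ meets every segment of length $L$. Over any compact
subset of $\omega$, $w_n$ vanishes for large $n$, and hence so does $w$.

Choose $y\in\omega$ with $|y|\leq L$. The double cone $|t|+|x-y|<L+4$ lies in
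$Z_\ell$ and contains $Z_1$. Since $Pw=0$, Proposition \ref{prop-holmgren} shows
that $w=0$ on $Z_1$.

Now apply Proposition \ref{prop-measure} to $w_n-w$. Its defect measure vanishes
over $\RR\times\omega$. A light ray starting from $\overline{Z_1}$ reaches
$\RR\times\omega$ within time $L$, without leaving $Z_\ell$. The measure
therefore vanishes over $\overline{Z_1}$. Thus $w_n\to w=0$ in $H^1(Z_1)$, a
contradiction.
\end{proof}

\begin{lemma}\label{lem-decay}
For each $\kappa>0$ there are $\eta(\kappa)>0$ and $C_\kappa$ with the following
property. If $D\geq2$, if $w\in H^1(B(z,D))$ solves \eqref{eq-w} in $B(z,D)$,
and if $|V|\leq\eta(\kappa)$ there, then
$$\|w\|_{H^1(z+Z_1)}\leq C_\kappa e^{-\kappa D}\|w\|_{H^1(B(z,D))}.$$
\end{lemma}
\begin{proof}
Put $m(z')=\|w\|_{H^1(z'+Z_1)}$. Cover $Z_\ell$ by $N$ translates of $Z_1$ with
centres in $B(0,2\ell)$. If $B(z',2\ell+2)\subset B(z,D)$, Lemma \ref{lem-loc}
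gives
$$m(z')\leq N(\eps+C_\eps\eta)\sup_{|z''-z'|\leq2\ell}m(z'').$$
Choose $\eps$, and then $\eta$, so that
$N(\eps+C_\eps\eta)\leq e^{-2\ell\kappa}$. Starting from $z$, the inequality can
be iterated $\lfloor(D-2)/(2\ell)\rfloor$ times.
\end{proof}

We now prove Proposition \ref{prop-cone}, with $u$, $w$ and $V$ as in Section
\ref{sect-proof}. Set
$$e_0=|\partial_tu|^2+|\nabla u|^2+u^2,\qquad
H(t,\rho)=\int_{|x|>\rho}e_0(t,x)\,dx.$$
Fix $\eta_0>0$ such that $|f_\infty'(s)|\leq\min(\eta(1),1/4)$ for
$|s|\leq\eta_0$, and let
$$\Omega=\{(t,x)\,:\,|x|>R_0,\ |u(t,x)|\leq\eta_0\}.$$
For $v\in H^1(\RR^d)$ and $r>0$, the divergence theorem gives
$\int_{|x|=r}v^2\leq\|v\|_{H^1}^2$. By \eqref{H2}, thin shells therefore carry
little energy:
\begin{equation}\label{shell}
\int_{\rho<|x|<\rho+\delta}e_0(t,x)\,dx\leq C\delta
\qquad(t\in\RR,\ \rho,\delta>0).
\end{equation}

\vspace{3mm}

\noindent{\it $\bullet$ First step: exponential decay inside $\Omega$.}\\
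We claim that, if $z=(t,x)$, $B(z,D)\subset\Omega$ and $D$ is large, then
\begin{equation}\label{inside}
\int_{B(x,1)}e_0(t)\leq Ce^{-D/4}
\Big(\|u(t)\|_{L^2(B(x,D))}^2+\|w\|_{H^1(B(z,D))}^2\Big).
\end{equation}
Since $V$ is bounded, the local energy inequality, averaged over initial times
in $(t-1,t)$, gives
$$\|w(t)\|_{L^2(B(x',1))}+\|\partial_tw(t)\|_{L^2(B(x',1))}
\leq C\|w\|_{H^1((t,x')+Z_3)}.$$
For $|x'-x|\leq D/4$, we bound the right-hand side by Lemma \ref{lem-decay},
with $\kappa=1$ and balls of radius $D/2$. Summing over a covering, we get
\begin{equation}\label{w-small}
\int_{B(x,D/4)}\big(w^2+|\partial_tw|^2\big)(t)
\leq CD^de^{-D}\|w\|_{H^1(B(z,D))}^2.
\end{equation}

At time $t$ we have $-\Delta u+u+f_\infty(u)=-\partial_tw$ in $B(x,D/4)$, with
$|f_\infty(u)|\leq|u|/4$. Multiply by $\psi^2u$, where
$\psi(x')=(e^{-|x'-x|/2}-e^{-D/8})_+$. This function is supported in
$\overline{B(x,D/4)}$ and satisfies
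$|\nabla\psi|^2\leq\frac12\psi^2+\frac12e^{-D/4}$. Using
$\nabla u\cdot\nabla(\psi^2u)=|\nabla(\psi u)|^2-|\nabla\psi|^2u^2$, we obtain
$$\int|\nabla(\psi u)|^2+\frac14\int\psi^2u^2
\leq\frac12e^{-D/4}\int_{B(x,D/4)}u^2+\int\psi^2|u\,\partial_tw|.$$
The function $\psi$ is bounded below on $B(x,1)$. So Young's inequality and
\eqref{w-small} give \eqref{inside}.

\vspace{3mm}

\noindent{\it $\bullet$ Second step: the exterior of a light cone.}\\
There is $\eps>0$, fixed from now on, such that for all $t_0$ and all
$\rho\geq R_0$,
\begin{equation}\label{light}
H(t_0,\rho)\leq\eps\quad\Longrightarrow\quad
\{|x|>\rho+|t-t_0|\}\subset\Omega.
\end{equation}
Indeed, the restriction of $U(t_0)$ to $|x|>\rho$ has an extension to $\RR^d$ of
norm at most $C\sqrt\eps$ in $X$, uniformly in $\rho\geq1$. Solve
$Pv+f_\infty(v)=0$ with these data. The primitive $F_\infty$ of $f_\infty$
satisfies $|F_\infty(s)|\leq C(|s|^{2+\sigma}+|s|^{p+1})$. Hence, for small
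$\eps$, conservation of energy shows that $v$ is global, with norm at most
$C\sqrt\eps$. By finite speed of propagation, $u=v$ for $|x|>\rho+|t-t_0|$. Each
time slice of this region is a union of unit balls, so \eqref{Linf} gives
\eqref{light}.

\vspace{3mm}

\noindent{\it $\bullet$ Third step: the light cone can be moved inwards.}\\
We claim that there are $\delta\in(0,1)$ and $T_1>1$ such that, for all $t_0$
and all $\rho\geq R_0$,
\begin{equation}\label{gain}
H(t_0,\rho)\leq\eps\quad\Longrightarrow\quad
H(t_0+s,\rho+s-\delta)\leq\eps\ \text{ for some }s\in[1,T_1].
\end{equation}
We may take $t_0=0$. For large $\Lambda$, let
$A(t)=\{\rho+t<|x|<\rho+t+\Lambda\}$. We estimate the energy beyond $A(t)$, and
then the energy in $A(t)$.

Put $D=(\Lambda-1)/2$. If $t\geq0$ and $|x|>\rho+t+\Lambda-1$, then
$B((t,x),D)\subset\Omega$ by \eqref{light}. Integrate \eqref{inside} over these
$x$. Since $u$ is bounded in $L^2$ and $(w,\partial_tw)$ is bounded in $X$,
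Fubini's theorem gives
$$H(t,\rho+t+\Lambda)\leq CD^{d+1}e^{-D/4}.$$
We fix $\Lambda$, independent of $\rho$ and $t$, so that this is at most
$\eps/4$.

In $\Omega$, the density $e=\frac12e_0+F_\infty(u)$ satisfies $0\leq e\leq e_0$,
because $|F_\infty(u)|\leq u^2/8$. For $|x|>R_0$, it also satisfies
$\partial_te=\mathrm{div}(\partial_tu\nabla u)$. Let
$\chi(s)=\min(s_+/\Lambda,1)$. For $t>0$,
\begin{align*}
\frac d{dt}\int\chi(|x|-\rho-t)\,e\,dx
&=-\frac1\Lambda\int_{A(t)}(e+\partial_tu\,\partial_ru)\,dx\\
&\leq-\frac1{4\Lambda}\int_{A(t)}\big((\partial_tu+\partial_ru)^2+u^2\big)\,dx.
\end{align*}
The integral being differentiated is non-negative, and is at most $\eps$ at
$t=0$. Hence there is $s\in[1,T_1]$ such that
$$\int_{A(s)}\big((\partial_tu+\partial_ru)^2+u^2\big)(s)\,dx
\leq\beta:=\frac{4\Lambda\eps}{T_1-1}.$$

To bound the gradient, take $\delta'\in(0,1)$ and a cut-off $\theta$ with values
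in $[0,1]$. We choose it to vanish outside $A(s)$, to equal $1$ at the points of
$A(s)$ at distance at least $\delta'$ from the boundary, and to satisfy
$|\nabla\theta|\leq1/\delta'$. Integrating by parts in $\int\theta|\nabla u|^2$,
and using \eqref{H2} and \eqref{shell}, we get
$$\int_{A(s)}|\nabla u(s)|^2\leq C\delta'+C\beta^{1/2}/\delta'.$$
For $\beta<1$, the choice $\delta'=\beta^{1/4}$ gives
$\int_{A(s)}e_0(s)\leq C\beta^{1/4}$. We fix $T_1$ so that this is at most
$\eps/4$. Then $H(s,\rho+s)\leq\eps/2$, and \eqref{shell} gives \eqref{gain} for
a fixed small $\delta$.

\vspace{3mm}

\noindent{\it $\bullet$ Fourth step: iteration.}\\
Choose $\rho_0\geq R_0$ with $H(0,\rho_0)\leq\eps$. Repeated use of \eqref{gain}
yields times $0=t_0<t_1<\cdots$ such that
$$1\leq t_{k+1}-t_k\leq T_1,\qquad H(t_k,\rho_0+t_k-k\delta)\leq\eps.$$
For $t\in[t_k,t_{k+1}]$ we have $k+1\geq t/T_1$, and \eqref{light} shows that
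$(t,x)\in\Omega$ when $|x|>\rho_0+t-k\delta$. The same argument applies to
$u(-t,x)$. Hence, for some $c_1<1$,
$$\{|x|>\rho_0+1+c_1|t|\}\subset\Omega.$$
Fix $c_0\in(c_1,1)$. There is $\nu>0$ such that $B(z,\nu|z|)\subset\Omega$ for
all large $z$ with $|x|\geq c_0|t|$. Proposition \ref{prop-cone} now follows from
\eqref{inside} and \eqref{Linf}.

\section{Proof of Theorem \ref{th-main}: uniqueness from infinity}
\label{sect-uc}

We prove Theorem \ref{th-uc}. Fix $c\in(c_0,1)$ and set
$\Gamma=\{|x|\geq c|t|\}$. We write $\partial$ for the space-time gradient.

\vspace{3mm}

\noindent{\it $\bullet$ First step: decay faster than any exponential.}\\
For some $\nu>0$ and all $z\in\Gamma$, the ball $B(z,\nu|z|)$ lies in the region
$|x|\geq c_0|t|$, and the supremum of $|V|$ on this ball tends to $0$ as
$|z|\to\infty$. So, for any $\kappa$, Lemma \ref{lem-decay} applies with
$D=\nu|z|$ when $|z|$ is large. Since $\|w\|_{H^1(B(z,D))}\leq C\sqrt D$, we
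deduce
\begin{equation}\label{super}
\int_\Gamma e^{\kappa|z|}\big(|\partial w|^2+w^2\big)\,dz<\infty
\qquad\text{for every }\kappa>0.
\end{equation}
This does not allow the usual quadratic Carleman weights. We need a weight with
linear growth.

\vspace{3mm}

\noindent{\it $\bullet$ Second step: construction of the weight.}\\
For $\zeta\in\RR^{1+d}$, put $\langle\zeta,\zeta\rangle=-\zeta_t^2+|\zeta_x|^2$.
We write $\Box=-\partial_t^2+\Delta$ and $\partial^\sharp v=(-\partial_tv,\nabla v)$,
and we denote the Hessian of $\varphi$ by $\varphi''$.

\begin{lemma}\label{lem-weight}
There are smooth functions $\varphi$ and $\mu$ on $\{x\neq0\}$, homogeneous of
degrees $1$ and $-1$, with the following properties. We have $0<\varphi\leq|z|$
in the interior of $\Gamma$, and $\varphi=0$ on $\partial\Gamma\setminus\{0\}$.
Moreover, with $Y=\partial^\sharp\varphi$, there are $K,\delta>0$ such that, on
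$\Gamma\setminus\{0\}$ and for all $\zeta\in\RR^{1+d}$,
\begin{align}
\varphi''(\zeta,\zeta)-\mu\langle\zeta,\zeta\rangle
+\frac K{|z|}\,d\varphi(\zeta)^2&\geq\frac\delta{|z|}|\zeta|^2,\label{pc1}\\
\varphi''(Y,Y)+\mu\langle Y,Y\rangle&\geq\frac\delta{|z|}.\label{pc2}
\end{align}
\end{lemma}
\begin{proof}
Write $r=|x|$ and $y=t/r$, and fix $\theta\in(c,1)$. We look for
$$\varphi=r\Phi(y),\qquad\mu=\theta a/r,\qquad\text{where }
a=\Phi-y\Phi'>0.$$
Put $b=-\Phi'/a$. Split $\zeta$ into its time, radial and angular parts
$(\zeta_t,\zeta_r,\zeta_\perp)$. Then
$$d\varphi(\zeta)=a(\zeta_r-b\zeta_t),\qquad Y=a\,(b,1,0),\qquad
r\varphi''(\zeta,\zeta)=\Phi''(y)(\zeta_t-y\zeta_r)^2+a|\zeta_\perp|^2.$$
Set
$$N_1=(1-yb)^2\Phi''+\theta a(1-b^2),\qquad N_2=(b-y)^2\Phi''+\theta a(1-b^2).$$
The formulas above give
\begin{align*}
r\big(\varphi''(\zeta,\zeta)-\mu\langle\zeta,\zeta\rangle\big)
&=N_1\zeta_t^2+(1-\theta)a|\zeta_\perp|^2\qquad\text{if }d\varphi(\zeta)=0,\\
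r\big(\varphi''(Y,Y)+\mu\langle Y,Y\rangle\big)&=a^2N_2.
\end{align*}
A quadratic form which is positive definite on $\ker d\varphi$ becomes positive
definite when a large multiple of $d\varphi^2$ is added. By homogeneity and
compactness of $\Gamma\cap\{|z|=1\}$, \eqref{pc1} and \eqref{pc2} thus hold as
soon as $a$, $N_1$ and $N_2$ are positive for $|y|\leq1/c$.

Consider first the concave $\Cc^{1,1}$ function
$$\Phi_0(y)=\sqrt{1-cy^2}\ \text{ for }|y|\leq1,\qquad
\Phi_0(y)=\frac{1-c|y|}{\sqrt{1-c}}\ \text{ for }|y|\geq1.$$
For $|y|>1$, we have $\Phi_0''=0$, $a=(1-c)^{-1/2}$ and $|b|=c$. So $N_1=N_2$ is
a positive constant. For $|y|<1$, we have $a=1/\Phi_0$, $b=cy$ and
$\Phi_0''=-c/\Phi_0^3$. Also $|b-y|\leq1-c\leq1-yb=\Phi_0^2$. Therefore
\begin{equation}\label{N}
N_2\geq N_1=-c\Phi_0+\theta\,\frac{1-c^2y^2}{\Phi_0}
\geq(\theta-c)\Phi_0\geq(\theta-c)\sqrt{1-c}.
\end{equation}

Let $\Phi$ be the convolution of $\Phi_0$ with an even non-negative mollifier
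supported in $[-\eps,\eps]$. Then $\Phi\leq1$, and $\Phi=\Phi_0$ for
$|y|\geq1+\eps$. Uniformly for $|y|\leq1+\eps$,
$$a=(1-cy^2)^{-1/2}+O(\eps),\qquad b=cy+O(\eps),\qquad
\Phi''\geq-c(1-cy^2)^{-3/2}-O(\eps).$$
So the lower bound in \eqref{N} holds there for $N_1$ and $N_2$, up to
$O(\eps)$. For small $\eps$, the functions $a$, $N_1$ and $N_2$ are thus
positive, $\Phi>0$ on $(-1/c,1/c)$, and $\Phi(\pm1/c)=0$.
\end{proof}

\noindent{\it $\bullet$ Third step: the Carleman estimate.}

\begin{lemma}\label{lem-carleman}
Let $\rho>0$. There are $C$ and $\tau_0$ such that
\begin{equation}\label{carleman}
\tau^3\int|z|^{-1}e^{2\tau\varphi}h^2\,dz\leq C\int e^{2\tau\varphi}|Ph|^2\,dz
\end{equation}
for all $\tau\geq\tau_0$ and all $h\in H^1$ with $Ph\in L^2$ and with compact
support in the interior of $\Gamma\cap\{|z|\geq\rho\}$.
\end{lemma}
\begin{proof}
By mollification, we may take $h$ smooth. Put $v=e^{\tau\varphi}h$,
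$q=\langle Y,Y\rangle$ and $g=\frac12\Box\varphi-\mu$, and regard $Y$ as a
derivation. Then
$$-e^{\tau\varphi}Ph=Sv+Av-2\tau\mu v,\qquad
S=\Box+\tau^2q-1,\qquad A=-2\tau(Y+g).$$
We have $\mathrm{div}\,Y=\Box\varphi$ and $Yq=2\varphi''(Y,Y)$. With
$\zeta=\partial^\sharp v$, integration by parts gives
\begin{align*}
\int\Box v\,(Y+g)v&=-\int\big(\varphi''(\zeta,\zeta)
-\mu\langle\zeta,\zeta\rangle\big)+\frac12\int(\Box g)v^2,\\
\int(\tau^2q-1)v\,(Y+g)v&=-\tau^2\int\big(\varphi''(Y,Y)+\mu q\big)v^2
+\int\mu v^2.
\end{align*}
Note that $d\varphi(\zeta)=Yv$. On the support of $v$, the functions $\mu$, $g$
and $\Box g$ are $O(|z|^{-1})$. Hence \eqref{pc1} and \eqref{pc2} yield
\begin{align*}
\|(S+A)v\|_{L^2}^2&\geq\|Av\|_{L^2}^2+2\int Sv\,Av\\
&\geq4\tau^2\|(Y+g)v\|_{L^2}^2
+4\tau\int|z|^{-1}\big((\delta\tau^2-C)v^2-K|Yv|^2\big).
\end{align*}
We have $|Yv|^2\leq2|(Y+g)v|^2+Cv^2$ and $|z|\geq\rho$. So, for large $\tau$, the
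right-hand side is at least $\delta\tau^3\int|z|^{-1}v^2$. The remaining term
$\|2\tau\mu v\|_{L^2}^2\leq C\tau^2\int|z|^{-1}v^2$ is absorbed.
\end{proof}

\noindent{\it $\bullet$ Fourth step: conclusion.}\\
Fix $\rho>0$ and a smooth function $\chi$, equal to $0$ on $(-\infty,2\rho]$ and
to $1$ on $[3\rho,\infty)$. Let $h=\chi(\varphi)w$ in $\Gamma$, and $h=0$
elsewhere. On the support of $h$ we have $|z|\geq2\rho$, and the first and second
derivatives of $\varphi$ are bounded. Apply \eqref{carleman} to $\psi(z/R)h$,
where $\psi\in\Cc_0^\infty$ equals $1$ near $0$. By \eqref{super}, we can let
$R\to\infty$. So \eqref{carleman} holds for $h$, with both sides finite.

We have $Ph=-Vh+k$, where $k=[P,\chi(\varphi)]w$ belongs to $L^2$ and is
supported in $\Gamma\cap\{\varphi\leq3\rho\}$. Since $V^2\leq C|z|^{-1}$ on
$\Gamma$, the term $Vh$ is absorbed for large $\tau$. This leaves
$$\tau^3\int_{\Gamma\cap\{\varphi\geq3\rho\}}|z|^{-1}w^2\,dz
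\leq C\|k\|_{L^2}^2.$$
Letting $\tau\to\infty$ and then $\rho\to0$, we find that $w=0$ for $|x|>c|t|$.
The Cauchy data of $w$ at $t=0$ thus vanish almost everywhere. Since $V$ is
bounded, $w=0$. This proves Theorem \ref{th-uc}, and completes the proof of
Theorem \ref{th-main}.

\section{Proof of Theorem \ref{th-res}}\label{sect-res}

We prove a statement about sequences of solutions, which will also be used in
Section \ref{sect-applis}.

\begin{prop}\label{prop-seq}
Let $u_n$ solve \eqref{eq} on $(-T_n,T_n)$, with $T_n\to\infty$. Assume that
$$\sup_n\sup_{|t|<T_n}\|U_n(t)\|_X<\infty,\qquad
\int_{-T_n}^{T_n}\!\int\gamma|\partial_tu_n|^2\longrightarrow0.$$
Then $\partial_tu_n(0)\to0$ in $L^2$, and a subsequence of $(u_n(0))$ has a
decomposition as in Theorem \ref{th-res}.
\end{prop}

For a bounded solution $u$, the total dissipation is finite by \eqref{energy}.
Theorem \ref{th-res} thus follows by taking $u_n=u(t_n+\cdot)$ and $T_n=t_n/2$.
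We now prove the proposition.

\vspace{3mm}

\noindent{\it $\bullet$ First step: all local limits are stationary.}\\
Let $(y_n)$ be any sequence in $\RR^d$. After extraction, either $y_n\to y$ or
$|y_n|\to\infty$. Put $\tilde f=f(y+\cdot,\cdot)$ in the first case and
$\tilde f=f_\infty$ in the second. We may also assume that
$\gamma_0(y_n+\cdot)\to\gamma_\infty$ locally uniformly, and that
$u_n(\cdot,y_n+\cdot)\to\tilde u$ in $\Cc^0_\loc(\RR,L^2_\loc)$.

The convergence also holds in $L^p_\loc$, so $P\tilde u+\tilde f(x,\tilde u)=0$
and $\gamma_\infty\partial_t\tilde u=0$. The limit inherits the energy and
Strichartz bounds. In particular $P\tilde u\in L^1_\loc(\RR,L^2)$, so $\tilde u$
is a solution in our sense. The pair $(\gamma_\infty,\tilde f)$ satisfies (GCC)
and (F). By Theorem \ref{th-main}, $\tilde u$ is independent of time.

Fix $h\in[0,1]$ and put $w_n=u_n(\cdot+h)-u_n$. Since $(y_n)$ was arbitrary, we
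have shown that
\begin{equation}\label{vanish}
\sup_{t\in[0,T]}\ \sup_{y\in\RR^d}\|w_n(t)\|_{L^2(B(y,1))}\longrightarrow0.
\end{equation}

\vspace{3mm}

\noindent{\it $\bullet$ Second step: convergence in the energy norm.}\\
By assumption, $\sqrt\gamma\,\partial_tw_n\to0$ in $L^2((0,T)\times\RR^d)$.
Together with \eqref{vanish} and Lemma \ref{lem-nl}\,ii), this gives $Pw_n\to0$
in $L^1((0,T),L^2)$. Proposition \ref{prop-obs} then shows that
$U_n(h)-U_n(0)\to0$ in $X$, for each $h\in[0,1]$.

The map $G(v)=-\Delta v+v+f(x,v)$ is Lipschitz from bounded sets of $H^1$ to
$H^{-1}$. Apply dominated convergence in the identities
$$u_n(1)-u_n(0)=\int_0^1\partial_tu_n\,dt,\qquad
\partial_tu_n(1)-\partial_tu_n(0)=-\int_0^1\big(G(u_n)+\gamma\partial_tu_n\big)dt.$$
We find that $\partial_tu_n(0)\to0$ in $L^2$ and $G(u_n(0))\to0$ in $H^{-1}$.

\vspace{3mm}

\noindent{\it $\bullet$ Third step: extraction of the equilibria.}\\
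This is the concentration-compactness argument of Lions \cite{Lions}. Put
$v_n=u_n(0)$. After extraction, $v_n\rightharpoonup Q_0\in\Ec$. Suppose that we
have found $Q_1,\dots,Q_J$ and centres $y_n^j$ which diverge from $0$ and from
one another, with $v_n(y_n^j+\cdot)\rightharpoonup Q_j$. Set
$$r_n=v_n-Q_0-\sum_{j=1}^JQ_j(\cdot-y_n^j).$$
Then $r_n\rightharpoonup0$, and $r_n(y_n^j+\cdot)\rightharpoonup0$ for each $j$.

If $\sup_y\|r_n\|_{L^2(B(y,1))}$ does not tend to $0$, then, after extraction,
$r_n(y_n^{J+1}+\cdot)\rightharpoonup Q_{J+1}\neq0$ for some new centres. These
diverge from $0$ and from the previous centres. So $Q_{J+1}$ is also the weak
limit of $v_n(y_n^{J+1}+\cdot)$, and it belongs to $\Ec_\infty$.

Every $Q\in\Ec_\infty$ satisfies
$$\|Q\|_{H^1}^2=-\int Qf_\infty(Q)
\leq C\big(\|Q\|_{H^1}^{2+\sigma}+\|Q\|_{H^1}^{p+1}\big),$$
so its norm is bounded below. Since
$\sum_j\|Q_j\|_{H^1}^2\leq\limsup\|v_n\|_{H^1}^2$, the process stops. At that
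stage $r_n\to0$ in $L^2_\loc$, and in $L^{p+1}$ by \eqref{lions} and
interpolation. Moreover,
$$\|r_n\|_{H^1}^2=\langle v_n|r_n\rangle_{H^1}+o(1)=-\int f(x,v_n)r_n+o(1).$$
For every $\delta>0$ we have
$|f(x,s)|\leq C\Un_{|x|\leq R_0}+\delta|s|+C_\delta|s|^p$. The last integral
therefore tends to $0$, and Proposition \ref{prop-seq} is proved.

\section{Applications to other problems}\label{sect-applis}

\subsection{Exponential stabilisation}

The following result contains Theorem \ref{th-simple}.

\begin{theorem}\label{th-stab}
Assume {\rm(GCC)}, {\rm(F)} and $sf(x,s)\geq0$ for all $(x,s)$. There is
$\lambda>0$, and for each $E_0$ there is $M$, such that every solution of
\eqref{eq} with $E(0)\leq E_0$ satisfies $E(t)\leq Me^{-\lambda t}E(0)$ for all
$t\geq0$.
\end{theorem}
\begin{proof}
We have $\frac12\|U\|_X^2\leq E\leq C(\|U\|_X^2+\|U\|_X^{p+1})$, so solutions
are global and bounded. Multiplying the stationary equations by $Q$ shows that
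$\Ec=\{0\}$ and $\Ec_\infty=\emptyset$.

We claim that, for all $E_0,\eta>0$, there is $T_*$ such that $E(0)\leq E_0$
implies $E(T_*)\leq\eta$. Otherwise there are solutions whose energies stay in
$[\eta,E_0]$ on $[0,2n^2]$. On some subinterval of length $2n$, the dissipation
is at most $E_0/n$. By Proposition \ref{prop-seq}, the states at the midpoints
of these subintervals tend to $0$ in $X$ along a subsequence. This contradicts
$E\geq\eta$.

Let $m(x)=\partial_sf(x,0)\geq0$. The claim also applies to the linear equation
in which $f$ is replaced by $m(x)s$. Its semigroup therefore has norm at most
$1/4$ at some time $T_2$.

Now let $\|U(0)\|_X\leq1$. The energy bound, \eqref{strichartz} and Lemma
\ref{lem-nl}\,i) give $\|u\|_{S([0,T_2])}\leq C\|U(0)\|_X$. For every $\delta>0$
we have $|f(x,s)-m(x)s|\leq\delta|s|+C_\delta|s|^p$. Duhamel's formula yields
$$\|U(T_2)\|_X\leq\Big(\frac14+C\delta+C_\delta\|U(0)\|_X^{p-1}\Big)\|U(0)\|_X.$$
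So the norm is halved in time $T_2$ on a small ball of $X$. Solutions in that
ball decay exponentially at a fixed rate. By the claim, every solution with
$E(0)\leq E_0$ is in the ball after a time depending only on $E_0$.
\end{proof}

\subsection{Global attractor}

\begin{corollary}
Assume {\rm(GCC)} and {\rm(F)}. Assume also that, for some $s_0$, we have
$sf(x,s)\geq0$ whenever $|x|\geq R_0$ or $|s|\geq s_0$. Then \eqref{eq} has a
compact global attractor in $X$. Every complete trajectory in the attractor
approaches $\Ec\times\{0\}$ as $t\to\pm\infty$.
\end{corollary}
\begin{proof}
We have $E\geq\frac12\|U\|_X^2-C$, so bounded sets have bounded forward orbits.
The set $\Ec$ is bounded and $\Ec_\infty$ is empty. By Theorem \ref{th-res},
every solution approaches $\Ec\times\{0\}$. The existence of the attractor then
follows from asymptotic compactness, see \cite{Hale}.

Let $u_n$ be solutions with bounded initial data, let $t_n\to\infty$, and put
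$v_n=u_n(t_n+\cdot)$. After extraction, $v_n$ converges in
$\Cc^0_\loc(\RR,L^2_\loc)$ to a bounded entire solution $v$.

If $|y_n|\to\infty$, any local limit of $v_n(\cdot,y_n+\cdot)$ is a bounded
entire solution with nonlinearity $f_\infty$. Its damping is a weak-$*$ limit of
$\gamma(y_n+\cdot)$, as one sees by writing
$\gamma\partial_tv_n=\partial_t(\gamma v_n)$. This damping satisfies (GCC), so
the limit is $0$ by Theorem \ref{th-stab}.

It follows that $v_n-v$ satisfies the assumption of Lemma \ref{lem-nl}\,ii) on
every interval $[-T',0]$. Duhamel's formula and the decay of the linear
semigroup give
$$\limsup_n\|(v_n-v,\partial_tv_n-\partial_tv)(0)\|_X\leq Ce^{-\lambda T'}.$$
Letting $T'\to\infty$ proves asymptotic compactness. Finally, a complete
trajectory in the attractor has finite dissipation on $\RR$, so the last
assertion follows from Proposition \ref{prop-seq}.
\end{proof}

\subsection{Nonlinear control}

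\begin{corollary}
Let $\omega\subset\RR^d$ be an open set such that $\Un_\omega$ satisfies
{\rm(GCC)}, and let $f$ be as in Theorem \ref{th-simple}. For each $E_0$ there
is $T_*$ with the following property. Any two states of energy at most $E_0$ are
joined in time $T_*$ by a solution of
$$Pu+f(u)=\Un_\omega v,\qquad v\in L^1((0,T_*),L^2).$$
\end{corollary}
\begin{proof}
We follow the strategy of \cite{DLZ}. By time reversal, it is enough to steer
each state to $0$. By Theorem \ref{th-stab}, the feedback $v=-\partial_tu$ brings
it into any given ball around $0$, in a time depending only on $E_0$.

Proposition \ref{prop-obs} gives, by duality, the exact controllability of the
linear equation in time $T$. So there is a bounded linear map
$(U_0,g)\mapsto(u,v)$, from $X\times L^1L^2$ to $S([0,T])\times L^1L^2$, such
that
$$Pu=g+\Un_\omega v,\qquad U(0)=U_0,\qquad U(T)=0.$$
Since $|f'(s)|\leq\delta+C_\delta|s|^{p-1}$, the map $u\mapsto f(u)$ from
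$S([0,T])$ to $L^1L^2$ has arbitrarily small Lipschitz constant near $0$. For
small $U_0$, the contraction principle gives a solution with $g=-f(u)$.
\end{proof}

\appendix
\section{Appendix: linear and nonlinear estimates}

Let $\bar p=5$ if $d=3$, and $\bar p=p+1$ if $d\leq2$. For a compact interval
$I$, we denote by $S(I)$ the space of functions $w$ with
$W=(w,\partial_tw)\in\Cc^0(I,X)$ and
$$\|w\|_{S(I)}=\sup_{t\in I}\|W(t)\|_X+\|w\|_{L^{\bar p}(I,L^{2\bar p})}<\infty.$$
The energy estimate, together with Sobolev's embedding if $d\leq2$ and the
Strichartz estimate \cite{GV} if $d=3$, gives for $t_0\in I$
\begin{equation}\label{strichartz}
\|w\|_{S(I)}\leq C_{|I|}\big(\|W(t_0)\|_X+\|Pw\|_{L^1(I,L^2)}\big).
\end{equation}
A solution of \eqref{eq} is required to belong to $S(I)$ on compact intervals.
Since $p<\bar p$, the standard local theory applies, see \cite{DLZ,JL}. Solutions
are unique, propagate at speed at most $1$, and satisfy \eqref{energy}. A bound
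on $\sup_I\|U\|_X$ and on $|I|$ gives a bound on $\|u\|_{S(I)}$.

Summing Sobolev's inequality over unit balls, and interpolating $L^3$ between
$L^2$ and $L^6$, one obtains
\begin{equation}\label{lions}
\|w\|_{L^3}^3\leq C\|w\|_{H^1}^{5/2}\sup_y\|w\|_{L^2(B(y,1))}^{1/2}.
\end{equation}

\begin{lemma}\label{lem-nl}
Let $u$ and $\tilde u$ range over a bounded subset of $S(I)$. Put $w=u-\tilde u$
and $g=f(x,u)-f(x,\tilde u)$.
\begin{itemize}
\item[i)] For each $\eps>0$,
$\|g\|_{L^1(I,L^2)}\leq\eps\|w\|_{S(I)}+C_\eps\|w\|_{L^\infty(I,L^2)}$.
\item[ii)] If $\sup_{t\in I}\sup_y\|w(t)\|_{L^2(B(y,1))}\to0$ along a sequence,
then $\|g\|_{L^1(I,L^2)}\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
By (F), for each $\delta>0$,
$$|g|\leq\big(C\Un_{|x|\leq R_0}+\delta+C_\delta(|u|+|\tilde u|)^{p-1}\big)|w|.$$
By H\"older's inequality, the last term is bounded in $L^1L^2$ by
$C_\delta\|w\|_{L^pL^{2p}}$. For i), interpolate $L^pL^{2p}$ between $L^1L^2$
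and $L^{\bar p}L^{2\bar p}$, and use Young's inequality. For ii), interpolate
between $L^{3/2}L^3$ and $L^{\bar p}L^{2\bar p}$, use \eqref{lions}, and finally
let $\delta\to0$.
\end{proof}

The theorem of Burq and Joly \cite[Theorem 1.1]{BJ} states that, for $\gamma_0$
as in (GCC), the semigroup of $Pw+\gamma_0\partial_tw=0$ has norm at most
$Me^{-\lambda t}$ on $X$. We use it in the following form.

\begin{prop}[Observability]\label{prop-obs}
There are $T,C>0$ such that, for every interval $I$ of length $T$ and every
$w\in S(I)$,
$$\|w\|_{S(I)}\leq C\big(\|\sqrt\gamma\,\partial_tw\|_{L^2(I\times\RR^d)}
+\|Pw\|_{L^1(I,L^2)}\big).$$
\end{prop}
\begin{proof}
Choose $T$ with $Me^{-\lambda T}\leq1/2$, and take $I=[0,T]$. Let $w^0$ solve
$Pw^0+\gamma_0\partial_tw^0=0$ with the same initial data as $w$. The energy
identity gives $\frac34\|W(0)\|_X^2\leq2\int_I\int\gamma_0|\partial_tw^0|^2$. By
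Duhamel's formula,
$\sup_I\|W-W^0\|_X\leq\|Pw+\gamma_0\partial_tw\|_{L^1L^2}$. Since
$\gamma_0\leq\gamma$, this bounds $\|W(0)\|_X$ as required, and
\eqref{strichartz} concludes the proof.
\end{proof}

Finally, we recall two classical results, valid in every dimension.

\begin{prop}[Holmgren--John, see \cite{John}]\label{prop-holmgren}
Let $w$ be a distribution solving $Pw=0$ in the double cone $|t|+|x-y|<R$. If
$w$ vanishes near the axis $x=y$, then it vanishes in the double cone.
\end{prop}

\begin{prop}[Defect measures, see \cite{Gerard,BG}]\label{prop-measure}
Let $O\subset\RR^{1+d}$ be open. Assume that $r_n\rightharpoonup0$ in
$H^1_\loc(O)$ and $Pr_n\to0$ in $L^2_\loc(O)$. After extraction, there is a
non-negative measure on $O\times\mathbb S^d$ whose projection to $O$ is the weak
limit of $|\partial r_n|^2\,dz$. Its support is a union of null
bicharacteristics of $\partial_t^2-\Delta$, each of them maximal in $O$.
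\end{prop}

\begin{thebibliography}{99}

\bibitem{ASS} S. Alexakis, V. Schlue and A. Shao, \emph{Unique continuation from
infinity for linear waves}, Adv. Math. 286 (2016).

\bibitem{AS} S. Alexakis and A. Shao, \emph{Global uniqueness theorems for linear
and nonlinear waves}, J. Funct. Anal. 269 (2015).

\bibitem{AB} S. Alinhac and M. S. Baouendi, \emph{A non uniqueness result for
operators of principal type}, Math. Z. 220 (1995).

\bibitem{AIN} L. Aloui, S. Ibrahim and K. Nakanishi, \emph{Exponential energy
decay for damped Klein--Gordon equation with nonlinearities of arbitrary growth},
Comm. Partial Differential Equations 36 (2011).

\bibitem{BG} N. Burq and P. G\'erard, \emph{Condition n\'ecessaire et suffisante
pour la contr\^olabilit\'e exacte des ondes}, C. R. Acad. Sci. Paris 325 (1997).

\bibitem{BJ} N. Burq and R. Joly, \emph{Exponential decay for the damped wave
equation in unbounded domains}, Commun. Contemp. Math. 18 (2016),
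arXiv:1408.6054.

\bibitem{BRS} N. Burq, G. Raugel and W. Schlag, \emph{Long time dynamics for
damped Klein--Gordon equations}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{CMY} R. C\^ote, Y. Martel and X. Yuan, \emph{Long-time asymptotics of
the one-dimensional damped nonlinear Klein--Gordon equation}, Arch. Ration. Mech.
Anal. 239 (2021).

\bibitem{DLZ} B. Dehman, G. Lebeau and E. Zuazua, \emph{Stabilization and control
for the subcritical semilinear wave equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 36
(2003).

\bibitem{Feireisl} E. Feireisl, \emph{Finite energy travelling waves for
nonlinear damped wave equations}, Quart. Appl. Math. 56 (1998).

\bibitem{FH} R. Froese and I. Herbst, \emph{Exponential bounds and absence of
positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87
(1982).

\bibitem{Gerard} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial
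Differential Equations 16 (1991).

\bibitem{GV} J. Ginibre and G. Velo, \emph{Generalized Strichartz inequalities
for the wave equation}, J. Funct. Anal. 133 (1995).

\bibitem{Hale} J. K. Hale, \emph{Asymptotic behavior of dissipative systems},
American Mathematical Society, 1988.

\bibitem{John} F. John, \emph{On linear partial differential equations with
analytic coefficients. Unique continuation of data}, Comm. Pure Appl. Math. 2
(1949).

\bibitem{JL} R. Joly and C. Laurent, \emph{Stabilization for the semilinear wave
equation with geometric control condition}, Anal. PDE 6 (2013).

\bibitem{LL} C. Laurent and C. Loyola, \emph{Global propagation of analyticity
and unique continuation for semilinear waves}, preprint (2024).

\bibitem{LZ} Z. Li and L. Zhao, \emph{Asymptotic decomposition for nonlinear
damped Klein--Gordon equations}, arXiv:1511.00437.

\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the
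calculus of variations. The locally compact case}, Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire 1 (1984).

\bibitem{Zuazua} E. Zuazua, \emph{Exponential decay for the semilinear wave
equation with localized damping in unbounded domains}, J. Math. Pures Appl. 70
(1991).

\end{thebibliography}

\end{document}
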